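\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newdefinition{rem}{Remark}
\newdefinition{defi}{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Eu}{\mathcal{E}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\rk}{\operatorname{rank}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\begin{frontmatter}

\title{Non existence of additional meromorphic first integrals\\ in the $n$ body problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the colinear $n$ body problem is not meromorphically integrable, for every $n\geq 3$ and all positive masses. More generally, in any dimension, every meromorphic first integral of the $n$ body problem is a function of the classical ones. The result persists after fixing the energy and the angular momentum, zero values included, unless the angular momentum confines each motion to a proper subspace. The proof uses no central configuration and no computer. It rests on a new criterion for families of maps close to the identity, which we apply to the monodromy of almost free motions.
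\end{abstract}

\end{frontmatter}

\section{Introduction}

We study the motion of $n\geq 3$ bodies with masses $m_1,\dots,m_n>0$ in dimension $d\geq 1$. In terms of the positions $q_i\in\C^d$ and velocities $v_i\in\C^d$, the Hamiltonian is
$$H=T(v)-V_{n,d}(q)=\frac12\sum_{i=1}^n m_i\,v_i^2-\sum_{1\leq i<j\leq n}\frac{m_im_j}{r_{ij}},$$
where $x\cdot y$ is the standard bilinear form of $\C^d$ and $x^2=x\cdot x$. For $d=1$ we put $r_{ij}=q_j-q_i$, so that the potential is rational. For $d\geq2$ the $r_{ij}$ are additional coordinates subject to $r_{ij}^2=(q_j-q_i)^2$, as in \cite{CombotAlg}. The collisions $r_{ij}=0$ are removed from the phase space. The classical first integrals are the energy, the total momentum, the position of the center of mass at time $0$, and the angular momentum. We view the latter as a skew form on $\C^d$,
$$L(q,v)(x,y)=\sum_{i=1}^n m_i\big((x\cdot q_i)(y\cdot v_i)-(y\cdot q_i)(x\cdot v_i)\big).$$

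Bruns \cite{Bruns} proved that there is no other algebraic first integral, and Julliard-Tosel \cite{Tosel} gave a complete proof allowing time dependence and other dimensions. Meromorphic first integrals have been studied through variational equations, with the theories of Ziglin \cite{Ziglin} and Morales, Ramis and Sim\'o \cite{MRS}. The planar $3$ body problem is treated in \cite{Boucher,Tsy1,Tsy2,MS}, where even a single additional first integral is eventually excluded, and the colinear $3$ body problem in \cite{Shibayama,BCS}. Combot \cite{Combot} proved, for all positive masses, the non integrability of the colinear problem for $n=3,4$ and of the planar problem for every $n\geq3$. Maciejewski, Przybylska and Combot \cite{MPC} then showed that the planar problem is not rationally integrable on any level $(h,\ell)\neq(0,0)$ of the energy and the angular momentum.

To our knowledge, three questions were left open: the colinear problem for $n\geq5$, the planar problem on the level $(0,0)$, and the existence of a single additional meromorphic first integral for $n\geq4$ and arbitrary masses. The difficulty in the colinear case is that all the eigenvalues of the Hessian at the real central configuration may belong to the Morales-Ramis list. For $n=4$, this already forces in \cite{Combot} a computer analysis of variational equations up to order $5$. We answer the three questions using other orbits, namely the almost free motions of very fast bodies.

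\begin{defi}\label{deflevel}
Let $\M$ be the phase space with the center of mass at rest at $0$. For $h\in\C$ and a skew form $\ell$ on $\C^d$, the level $\M_{h,\ell}$ is the set of points of $\M$ where $H=h$, $L=\ell$, and the differentials of $H$ and of the $d(d-1)/2$ components of $L$ are independent. A meromorphic first integral on this level is a meromorphic function $F(z,t)$ on $\M_{h,\ell}\times\mathbb{D}$, where $\mathbb{D}\subset\C$ is a disc, such that $\partial_tF+X_HF=0$. Here $X_H$ is the Hamiltonian vector field of $H$.
\end{defi}

No growth condition is imposed, at the collisions or at infinity. In particular $F$ may have no leading term at high velocities, and the method of Bruns does not apply. We replace it by the following criterion.

Let $B\subset\C^N$ be a domain and $X$ a holomorphic vector field on $B$. A family of maps $g_\ep$ has \emph{leading term} $\ep^kX$ if $g_\ep(x)$ is holomorphic in $(x,\ep)$ near $B\times\{0\}$ and $g_\ep=\id+\ep^kX+O(\ep^{k+1})$. It \emph{preserves} a family of functions $F_\ep$ if, on each relatively compact open subset of $B$, we have $F_\ep\circ g_\ep=F_\ep$ for all small $\ep\neq0$.

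\begin{thm}\label{thmcrit}
Let $\Eu$ be a holomorphic vector field on $B$, and let $\mathcal{S}_k$, $k\geq1$, be sets of holomorphic vector fields on $B$ with $[\Eu,X]=kX$ for $X\in\mathcal{S}_k$. Assume that for every $K$, the fields of $\bigcup_{k\geq K}\mathcal{S}_k$ span the tangent space at some point of $B$. Let $F_\ep$, $0<|\ep|<\ep_0$, be meromorphic functions on $B$, with arbitrary dependence on $\ep$. If for every $k$ and every $X\in\mathcal{S}_k$ some family with leading term $\ep^kX$ preserves $(F_\ep)$, then at least one $F_\ep$ is constant.
\end{thm}

The idea of obtaining vector fields as limits of maps close to the identity comes from the theory of non discrete pseudogroups \cite{Ghys,Nakai,LR}, and the use of monodromy against first integrals goes back to \cite{Ziglin}. Our results on the $n$ body problem hold for all $n\geq3$ and all positive masses.

\begin{thm}\label{thmmain1}
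The potential $V_{n,1}$ of the colinear $n$ body problem is not meromorphically integrable. Moreover, on each energy level $H=h$ of $\M$, every meromorphic first integral is constant.
\end{thm}

\begin{thm}\label{thmmain2}
Let $d\geq1$, $h\in\C$, and let $\ell$ be a skew form on $\C^d$ such that
\begin{equation}\label{eqrank}
d\leq n-1+\tfrac12\rk\ell .
\end{equation}
Then $\M_{h,\ell}$ is a non empty connected manifold, and every meromorphic first integral on it is constant.
\end{thm}

\begin{thm}\label{thmmain3}
In any dimension $d\geq1$, every first integral of the $n$ body problem which is meromorphic in the positions, the mutual distances, the velocities and the time is functionally dependent on the classical first integrals. In particular, $V_{n,d}$ is not meromorphically integrable in the Liouville sense.
\end{thm}

Condition \eqref{eqrank} holds for every $\ell$ if $d\leq n-1$, and for every $\ell\neq0$ if $d=n$. So Theorem \ref{thmmain2} covers all levels on the line and in the plane, including the level $(0,0)$ excluded in \cite{MPC}. In space it covers all levels except $n=3$, $\ell=0$, where the plane of the motion is indeed an additional first integral. We will see in Section \ref{secall} that \eqref{eqrank} cannot be dropped. Theorem \ref{thmmain3} contains the theorem of Bruns, since the coefficients of the minimal polynomial of an algebraic first integral are rational first integrals.

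These results concern the complex phase space, and say nothing about first integrals which are only real analytic. Also, proofs by variational equations only need the first integrals near one orbit, whereas ours uses them at arbitrarily high velocities.

\section{The non integrability criterion}

This section proves Theorem \ref{thmcrit}. We assume that no $F_\ep$ is constant, and we call $k$ the degree of $X\in\mathcal{S}_k$. By analytic continuation, all our assumptions remain true when $B$ is replaced by a smaller domain.

\subsection{Choice of a ray}

We will let $\ep$ tend to $0$ along a ray $\arg\ep=\theta$. For $X$ of degree $k$, we write $\hat X=e^{\ii k\theta}X+e^{-\ii k\theta}\bar X$ for the real vector field whose flow is $\dot x=e^{\ii k\theta}X(x)$. Lie derivatives are denoted by $\Lie$.

\begin{lem}\label{lemray}
After shrinking $B$, there are $\theta$ and $K_0$ with the following properties.
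\begin{itemize}
\item[(i)] At each point, the fields of degree $\geq K_0$ span the complex tangent space, and the fields $\hat X$ span the real tangent space.
\item[(ii)] If a current $\Theta$ on an open subset of $B$ satisfies $\Lie_{\hat X}\Theta=0$ for all $X$, then $\Lie_X\Theta=0$ for all $X$ of degree $\geq K_0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $jX(x)=(X(x),DX(x))\in\C^{N+N^2}$. The maximum over $x$ of the dimension of the span of the $jX(x)$, $\deg X\geq K$, is a non increasing function of $K$. So it equals a constant $s$ for $K\geq K_0$. Choose $X_1,\dots,X_s$ of degrees $k_j\geq K_0$ with generically independent jets. Then choose $Y_1,\dots,Y_s$ of degrees $l_i>\max_j k_j$ with the same property. We shrink $B$ so that both families of jets are everywhere independent, and so that the fields of degree $\geq K_0$ span everywhere. The jet of any field of degree $\geq K_0$ is now a combination of the $jX_j$ with holomorphic coefficients. In particular $jY_i=\sum_jA_{ij}\,jX_j$ with $A$ invertible, and the $X_j$ span the tangent space.

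The jets of the $\hat X_j,\hat Y_i$ are obtained from those of the $X_j,\bar X_j$ by the matrix
$$\begin{pmatrix}\operatorname{diag}(e^{\ii k_j\theta})&\operatorname{diag}(e^{-\ii k_j\theta})\\ \operatorname{diag}(e^{\ii l_i\theta})\,A&\operatorname{diag}(e^{-\ii l_i\theta})\,\bar A\end{pmatrix}.$$
Expand its determinant along the first $s$ columns. We get a trigonometric polynomial in $\theta$. Its highest frequency $\sum l_i-\sum k_j$ occurs in a single term, with coefficient $\pm\det A\neq0$. So for some $\theta$ the matrix is invertible at a given point, and everywhere after shrinking $B$. This gives (i). It also gives (ii), because $\Lie_X\Theta$ depends on $X$ only through $jX$, linearly over smooth functions.
\end{proof}

\subsection{An invariant current}

\begin{lem}\label{lemcurrent}
On some ball $B_1\subset B$ there is a non zero closed positive $(1,1)$-current $\Theta$ such that $\Lie_{\hat X}\Theta=0$ for all $X$.
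\end{lem}

\begin{proof}
Write locally $F_\ep=f/g$ with $f,g$ coprime, and put $\Theta_\ep=\ii\partial\bar\partial\log(|f|^2+|g|^2)$. This is a well defined closed positive current on $B$. It is invariant under the local biholomorphisms which preserve $F_\ep$, and it vanishes on no open set because $F_\ep$ is not constant.

Let $g_\ep$ be a family with leading term $\ep^kX$ which preserves $(F_\ep)$, and let $\ep\to0$ along the ray. By the convergence of Euler's scheme, the iterate of $g_\ep$ of order $\lfloor \tau|\ep|^{-k}\rfloor$ tends to the time $\tau$ flow of $\hat X$, for $\tau$ of either sign. The convergence is locally uniform where this flow is defined, and the derivatives converge too since the maps are holomorphic. Hence every finite composition $\Psi$ of such flows is a limit of maps $\Psi_\ep$ with $\Psi_\ep^*\Theta_\ep=\Theta_\ep$.

Fix $x_0\in B$. By Lemma \ref{lemray}(i), there is a ball $B_1\Subset B$ centered at $x_0$ such that each $y\in\overline{B_1}$ is sent to $x_0$ by some $\Psi$. Let $B_0\Subset B_1$ be a concentric ball. For small $\ep$, the maps $\Psi_\ep$ send a fixed neighbourhood of $y$ injectively into $B_0$, and their derivatives and inverse derivatives are bounded. Covering $\overline{B_1}$ by finitely many such neighbourhoods, we find a constant $C$ such that
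$$\operatorname{mass}(\Theta_\ep,B_1)\leq C\operatorname{mass}(\Theta_\ep,B_0)$$
for all small $\ep$ on the ray. Divide $\Theta_\ep$ by its mass on $B_0$. Positive currents of bounded mass form a weakly compact set \cite[Chapter III]{Demailly}, so a subsequence converges on $B_1$ to a closed positive current $\Theta$. Its mass on $\overline{B_0}$ is at least $1$. If $\Psi$ is the flow of $\hat X$ for a small time and $\eta$ is a test form, then $\Psi_\ep^*\eta\to\Psi^*\eta$ uniformly, with supports in a fixed compact set. So the invariance passes to the limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmcrit}]
Let $X,Z$ have degree $\geq K_0$. By Lemma \ref{lemray}(ii) and $d\Theta=0$, we have $d(\iota_X\Theta)=0$. As $\iota_X\Theta$ has type $(0,1)$, this gives $\partial(\iota_X\Theta)=0$, so its coefficients are antiholomorphic functions. Thus $\Theta(X,\bar Z)$ is antiholomorphic. Exchanging $X$ and $Z$ and using that $\Theta$ is real, we see that it is also holomorphic, hence constant.

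So $\Theta(\cdot,\bar Z)$ belongs to the space $\Omega$ of holomorphic $1$-forms $\alpha$ on $B_1$ such that $\alpha(X)$ is constant for all $X$ of degree $\geq K_0$. These fields span the tangent space, so $\dim\Omega\leq N$. For $\alpha\in\Omega$ and $X$ of degree $k\geq K_0$,
$$(\Lie_\Eu\alpha)(X)=-\alpha([\Eu,X])=-k\,\alpha(X).$$
Hence $\Lie_\Eu$ acts on $\Omega$, and the linear form $\alpha\mapsto\alpha(X)$ is zero unless $-k$ is an eigenvalue of this action. It is therefore zero for all large $k$. The fields of large degree span the tangent space at generic points, so $\Omega=0$. Thus $\Theta(\cdot,\bar Z)=0$ for all $Z$ of degree $\geq K_0$, and $\Theta=0$. This contradicts Lemma \ref{lemcurrent}.
\end{proof}

\section{The levels of the energy and the angular momentum}

From now on we write $V=V_{n,d}$, and until Section \ref{secall} we fix $(h,\ell)$ satisfying \eqref{eqrank}.

\subsection{Notation}

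Let $M=\sum m_i$ and $E_1=\{x\in\C^n,\ \sum m_ix_i=0\}$, with the form $\langle x,y\rangle=\sum m_ix_iy_i$. Positions and velocities belong to $E=E_1\otimes\C^d$, which carries the product form, also written $\langle\,,\rangle$. Gradients $\partial_q,\partial_v$ refer to this form, and
$$X_f=(\partial_vf,-\partial_qf),\qquad \{f,g\}=X_fg,\qquad [X_f,X_g]=X_{\{f,g\}}.$$
The Hamiltonian fields of the components of $L$ span the infinitesimal rotations $(\rho q,\rho v)$, $\rho\in\mathfrak{so}(d,\C)$.

The letters $a,b,c,e$ denote pairs of bodies, and two pairs are adjacent if they share exactly one body. For $e=(i,j)$ with $i<j$, we put $\mu_e=m_im_j$, $q_e=q_j-q_i$ and $v_e=v_j-v_i$. We define $\xi_e\in E_1$ by $\langle\xi_e,x\rangle=x_j-x_i$. The number $\kappa_{ab}=\langle\xi_a,\xi_b\rangle$ is $1/m_i+1/m_j$ if $a=b=(i,j)$, it is $\pm1/m_j$ if $a,b$ are adjacent at $j$, and it is $0$ otherwise. Finally $\Delta(x,y)=x^2y^2-(x\cdot y)^2$, and a subspace of $\C^d$ is non degenerate if the form $x\cdot y$ is non degenerate on it.

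We will use the infinitesimal rigidity of the complete graph.

\begin{lem}\label{lemrigid}
Let $W\subset\C^d$ be non degenerate and $x,x'\in E_1\otimes W$. Assume that the $x_i$ span a non degenerate subspace $P$, with $P=W$ or $\dim P=n-1$. If $x_e\cdot x'_e=0$ for all $e$, then $x'=\rho x$ for some $\rho\in\mathfrak{so}(W)$.
\end{lem}

\begin{proof}
View $x,x'$ as linear maps $E_1\to W$ sending $\xi_e$ to $x_e,x'_e$. The quadratic form $x(\xi)\cdot x'(\xi)$ vanishes on the basis $\xi_{(1,j)}$ and on the differences of its elements, so it is zero. Thus $x(\xi)\cdot x'(\eta)=-x(\eta)\cdot x'(\xi)$. In both cases, $x(\xi)=0$ implies $x'(\xi)=0$. So $x'=\rho x$ for a linear map $\rho:P\to W$ which is skew on $P$. It extends to a skew map of $W=P\oplus P^\perp$.
\end{proof}

\subsection{Free motions}

\begin{defi}\label{defgood}
A point $z=(q,v,r)\in\M$ with $T(v)=0$ and $L(z)=\ell$ is \emph{good} if the following conditions hold.
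\begin{itemize}
\item[(G1)] The $v_i$ span a non degenerate subspace $P$ of dimension $p=\min(d,n-1)$, and the orthogonal projections $q_i''$ of the $q_i$ on $P^\perp$ span $P^\perp$.
\item[(G2)] All $v_e^2$ are non zero. If $d\geq2$, so are all $v_i^2$, $\Delta(v_i,v_j)$ and $\Delta(v_a,v_b)$, for $i\neq j$ and $a\neq b$.
\item[(G3)] The roots $t$ of all the polynomials $(q_e+tv_e)^2$ if $d\geq2$, or $q_e+tv_e$ if $d=1$, are simple and pairwise distinct.
\end{itemize}
\end{defi}

These conditions are open in $\{T=0,L=\ell\}$. At a good point, the differentials of $T$ and of the components of $L$ are independent. Indeed, suppose that $\lambda(v,0)+(\rho q,\rho v)=0$. Then $\rho$ kills $P$, so it takes its values in $P^\perp$. Hence $\lambda=0$, and then $\rho=0$ by (G1).

Let $\mathcal{A}_v=\{q\in E,\ L(q,v)=\ell\}$. The direction of this affine space is the orthogonal of the vectors $\rho v$. So when $v$ is as in (G1), Lemma \ref{lemrigid} gives
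\begin{equation}\label{eqdir}
\text{direction of }\mathcal{A}_v=\operatorname{Span}(\xi_e\otimes v_e).
\end{equation}
This direction contains the vector $\eta_k=\big((\delta_{ik}-m_k/M)v_k\big)_i$, since $L(\eta_k,v)=0$. Adding $s\eta_k$ to $q$ adds $\pm sv_k$ to $q_e$ if $k\in e$, and leaves the other $q_e$ unchanged.

\begin{lem}\label{lemgood}
Good points exist.
\end{lem}

\begin{proof}
For $d=1$, take $v=x^1+\ii x^2$, where $x^1,x^2\in E_1$ are real and orthonormal and $x^1$ has distinct coordinates. Then any generic $q$ works. Assume now $d\geq2$.

By \eqref{eqrank}, $d-p\leq\frac12\rk\ell$. So there are subspaces $Q$ of dimension $d-p$ with $\ell|_{Q\times Q}=0$ and $Q\cap\ker\ell=0$. Choose one on which the form $x\cdot y$ has maximal rank. Suppose that it has a non zero vector $x$ in its radical, and let $Q_1\subset Q$ be a complement of the radical. Pick $y$ with $\ell(y,x)(y\cdot x)\neq0$. The transvection $x'\mapsto x'+s\,\ell(y,x')y$ preserves $\ell$. The image of $Q_1\oplus\C x$ has Gram determinant
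$$2s\,\ell(y,x)(y\cdot x)\det\operatorname{Gram}(Q_1)+O(s^2),$$
which contradicts maximality for small $s\neq 0$. So $Q$ is non degenerate. We put $P=Q^\perp$, with an orthonormal basis $o_1,\dots,o_p$.

The cone $\mathcal{C}_P=\{v\in E_1\otimes P,\ T(v)=0\}$ is an irreducible quadric, as $p\geq2$. Let $x^1,\dots,x^p\in E_1$ be real and orthonormal. The point $\sum\lambda_\alpha x^\alpha\otimes o_\alpha$, with all $\lambda_\alpha\neq0$ and $\sum\lambda_\alpha^2=0$, lies on $\mathcal{C}_P$ and spans $P$. Each quantity in (G2) involves one or two independent real linear forms on $E_1$. It is non zero at $x^1\otimes o_1+\ii x^2\otimes o_2$ when $x^1$, or $x^1,x^2$, span the vectors dual to these forms. So a generic $v\in\mathcal{C}_P$ spans $P$ and satisfies (G2).

For such a $v$, the image of $q\mapsto L(q,v)$ is the space of skew forms vanishing on $Q\times Q$. So $\mathcal{A}_v\neq\emptyset$. For $q\in\mathcal{A}_v$, a vector of $Q$ orthogonal to all $q_i$ lies in $\ker\ell$, so it is zero. This gives (G1). Now move $q$ along $\eta_k$, with $k\in b$. Then $\Delta(q_b,v_b)$ is a polynomial in $s$ with leading coefficient $\Delta(v_k,v_b)\neq0$. If moreover $k\notin a$, the roots of $(q_a+tv_a)^2$ do not move, while for fixed $t$ the polynomial $(q_b\pm sv_k+tv_b)^2$ in $s$ is non zero. So a generic $q\in\mathcal{A}_v$ satisfies (G3), and it has no collision since $\mathcal{A}_v$ is invariant under $q\mapsto q+tv$.
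\end{proof}

The free orbit $\Gamma_z$ of a good point is the set of points of $\M$ lying above the line $(q+tv,v)$, $t\in\C$. For $d=1$ it is the punctured $t$-plane. For $d\geq2$ it is a covering of the punctured $t$-plane. By (G3), a turn around a root of $(q_e+tv_e)^2$ changes the sign of $r_e$ only, so $\Gamma_z$ is connected.

\subsection{Irreducibility}

\begin{prop}\label{propirr}
The variety $\{H=h,L=\ell\}\subset\M$ is irreducible.
\end{prop}

\begin{proof}
We first show that $Y=\{(q,v)\in E\times E,\ L=\ell\}$ is irreducible. A point $(q,v)$ defines a linear map $x\mapsto\big((x\cdot q_i)_i,(x\cdot v_i)_i\big)$ from $\C^d$ to the symplectic space $E_1\times E_1$, and $L$ is the pull back of the symplectic form. Let $Y_k\subset Y$ be the set where this map has a kernel of dimension $k$. The kernel lies in $\ker\ell$, whose dimension we denote by $d_0$. By Witt's theorem, the injective maps from a space of dimension $j$ with a prescribed pull back form at most one orbit of the symplectic group. This orbit is smooth and connected, of dimension $2(n-1)j-j(j-1)/2$. Hence, with $D=2(n-1)d-d(d-1)/2$,
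$$\dim Y_k\leq k(d_0-k)+2(n-1)(d-k)-\tbinom{d-k}{2}=D+k\Big(d_0+d-2(n-1)-\frac{3k+1}{2}\Big).$$
Condition \eqref{eqrank} reads $d_0+d\leq2(n-1)$, so $\dim Y_k<D$ for $k\geq1$. Every component of $Y$ has dimension $\geq D$. So $Y$ is the closure of the connected manifold $Y_0$.

The variety $\tilde Y=\{L=\ell\}\subset\M$ is an unramified covering of $Y$ minus the collisions. The free orbit of a good point lies above $Y_0$, is connected and contains a whole fiber. So $\tilde Y$ is irreducible.

Consider the projection $\pi(q,v,r)=(q,r)$ on $\tilde Y$. Its fibers are affine spaces, whose directions contain the vectors $\xi_e\otimes q_e$. As $T(\xi_e\otimes q_e)=\kappa_{ee}r_e^2/2\neq0$, the function $H$ is non constant on every fiber. Let $Z$ be a component of $\{H=h\}\subset\tilde Y$. It has codimension $1$ in $\tilde Y$, and positive codimension in each fiber. Hence $\pi^{-1}(\pi(Z))$ has the dimension of $\tilde Y$, and $\pi(Z)$ is dense in $\pi(\tilde Y)$. It is therefore enough to show that the quadric $T=h+V(q)$ is irreducible in a generic fiber.

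For $d=1$, this holds whenever $h+V(q)\neq0$, since $T$ has rank $n-1\geq2$. For $d\geq2$, take $P$ as in (G1), and $q\in E_1\otimes P$ real in an orthonormal basis, spanning $P$, without collision and with $q_1,q_2,q_3$ not aligned. As in Lemma \ref{lemgood}, there is $v$ with $L(q,v)=\ell$. The three vectors $\xi_e\otimes q_e$, $e\subset\{1,2,3\}$, are real and independent, so $T$ has rank $3$ on their span. This is an open condition on $q$, and it makes the quadric irreducible.
\end{proof}

\section{Monodromy at high velocities}

\subsection{Rescaling}

Let $H_\ep=T-\ep V$. For $\ep\neq0$, the map
\begin{equation}\label{eqscale}
(q,v,r,t)\mapsto(\ep q,\,v/\ep,\,\ep r,\,t_0+\ep^2t)
\end{equation}
sends the solutions of $H_\ep$ on $\{H_\ep=\ep^2h,L=\ell\}$ to the solutions of $H$ on $\{H=h,L=\ell\}$. Fix a good point $z_0$. Near $z_0$, complete $H_\ep-\ep^2h$ and the components of $L-\ell$ into a coordinate system, by functions independent of $\ep$. For small $\ep$, these functions identify a piece of $\{H_\ep=\ep^2h,L=\ell\}$ with a fixed ball $B$. We also view $B$ as an open set of good points of $\{T=0,L=\ell\}$. In particular $\M_{h,\ell}$ is non empty, and it is connected by Proposition \ref{propirr}.

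Let $\gamma$ be a loop in $\Gamma_{z_0}$ based at $z_0$. Continuing the solutions of $H_\ep$ along the corresponding closed path of complex time defines a map $\Phi_\gamma^\ep$ near $z_0$. It is holomorphic in $(z,\ep)$, it preserves $H_\ep$ and $L$, and $\Phi^0_\gamma=\id$. We will use finitely many loops, and we take $B$ inside a neighbourhood $\mathcal{U}\subset\M$ of $z_0$ on which all these maps are defined.

The field $\Eu=(q,-v)$ preserves the symplectic form and is tangent to $B$.

\begin{defi}
A holomorphic function $f$ on $\mathcal{U}$ is \emph{admissible of degree $k\geq1$} if $\Eu f=kf$ and some word in the $\Phi_\gamma^\ep$ and their inverses has leading term $\lambda\ep^kX_f$, with $\lambda\in\C^*$. For $z\in B$, we denote by $\mathcal{V}_K(z)$ the span of the $X_f(z)$, for $f$ admissible of degree $\geq K$.
\end{defi}

Admissible functions commute with $T$ and $L$, so $\mathcal{V}_K(z)\subset T_zB$. The commutator of two families with leading terms $\ep^kX$ and $\ep^lY$ has leading term $\pm\ep^{k+l}[X,Y]$. So the bracket of admissible functions of degrees $k,l$ is admissible of degree $k+l$.

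\begin{prop}\label{propred}
Assume that for every $K$ there is $z\in B$ with $\mathcal{V}_K(z)=T_zB$. Then every meromorphic first integral on $\M_{h,\ell}$ is constant.
\end{prop}

\begin{proof}
Let $F$ be a non constant first integral. It cannot depend on $t$ alone, so there is $t_0\in\mathbb{D}$ such that $F(\cdot,t_0)$ is a non constant meromorphic function. Its pull back by \eqref{eqscale} defines a meromorphic function $F_\ep$ on $B$, which is non constant since $\M_{h,\ell}$ is connected. For small $\ep$, the closed time path $t_0+\ep^2\gamma$ stays in $\mathbb{D}$. So the maps induced on $B$ by the $\Phi_\gamma^\ep$ preserve $(F_\ep)$, and so do all words in them. A word with leading term $\lambda\ep^kX_f$ induces on $B$ a family with leading term $\lambda\ep^kX_f|_B$. If $f$ is admissible of degree $k$, then $[\Eu,X_f]=X_{\Eu f}=kX_f$. This contradicts Theorem \ref{thmcrit}.
\end{proof}

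\subsection{The monodromy at order $2$}

Let $|v_e|$ be a branch of $\sqrt{v_e^2}$ on $\mathcal{U}$, with $|v_e|=v_e$ if $d=1$, and put
$$u_e=\mu_e/|v_e|.$$
The equation $X_TS=V$ has the explicit solution
$$S=\sum_eu_e\log r_e\quad(d=1),\qquad S=\frac12\sum_eu_e\log\frac{q_e\cdot v_e+r_e|v_e|}{q_e\cdot v_e-r_e|v_e|}\quad(d\geq2).$$
The arguments of the logarithms do not vanish on $\Gamma_z$, because $\Delta(q_e,v_e)\neq0$ when $d\geq2$. So continuation along $\gamma$ adds to $S$ the function $V_\gamma=\oint_\gamma V\,dt$, which is a linear combination of the $u_e$ with constant coefficients. The gradient $\psi=\partial_qS$ is single valued on $\Gamma_z$, and equals
\begin{equation}\label{eqpsi}
\psi=\sum_e\frac{u_e}{q_e}\,\xi_e\quad(d=1),\qquad \psi=\sum_e\mu_e\,\xi_e\otimes\frac{r_e^2v_e-(q_e\cdot v_e)q_e}{\Delta(q_e,v_e)\,r_e}\quad(d\geq2).
\end{equation}

\begin{lem}\label{lemmagnus}
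As an operator on functions, $(\Phi_\gamma^\ep)^*=\exp\big(-\ep X_{V_\gamma}+\ep^2X_{G_\gamma}+O(\ep^3)\big)$, where
$$G_\gamma=\{V_\gamma,S\}+\frac12\oint_\gamma\langle\psi,\psi\rangle\,dt .$$
\end{lem}

\begin{proof}
Let $\varphi_t$ be the free flow, and write $f_t=f\circ\varphi_t$ for a function $f$. If $\varphi_t(\zeta(t))$ is a solution of $H_\ep$, then $\dot\zeta=-\ep X_{V_t}(\zeta)$. Iterating this equation along $\gamma$ gives
$$(\Phi_\gamma^\ep)^*=1-\ep\oint X_{V_t}\,dt+\ep^2\iint_{s<t}X_{V_s}X_{V_t}\,ds\,dt+O(\ep^3),$$
where $s<t$ refers to the order along $\gamma$. Taking the logarithm, as in \cite{Magnus}, we obtain the stated form with
$$G_\gamma=\frac12\iint_{s<t}\{V_s,V_t\}\,ds\,dt=\frac12\oint\{S_t-S,V_t\}\,dt=\frac12\oint\{S,V\}_t\,dt+\frac12\{V_\gamma,S\}.$$
Differentiating $X_TS=V$ gives $X_T\psi=\partial_qV$ and $X_T\partial_vS=-\psi$. Therefore
$$\{S,V\}=\langle\partial_vS,X_T\psi\rangle=X_T\langle\partial_vS,\psi\rangle+\langle\psi,\psi\rangle .$$
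The variation of $\langle\partial_vS,\psi\rangle$ along $\gamma$ is $\langle\partial_vV_\gamma,\psi\rangle=\{V_\gamma,S\}$, and the formula follows.
\end{proof}

\subsection{Reduction to two properties}

Let $\mathcal{Z}_z$ be the span of $X_T=(v,0)$ and of the rotations $(\rho q,\rho v)$. It is the symplectic orthogonal of $T_zB$. The identity $T=\frac1{2M}\sum\mu_ev_e^2$ gives
\begin{equation}\label{eqXT}
X_T=-\frac1M\sum_e|v_e|^3X_{u_e}.
\end{equation}
For $w\in E$, we write $\partial_w$ for the derivative in $q$ in the direction $w$.

\begin{lem}\label{lemalt}
Assume that the $u_e$ are admissible of degree $1$. Let $\mathcal{F}$ be a set of admissible functions which are rational in $q$ for fixed $v$. Assume that at each point $z=(q,v,r)$ of a dense open subset of $B$,
\begin{itemize}
\item[(A)] if $\partial_wf(\cdot,v)$ is a polynomial on $\mathcal{A}_v$ for all $f\in\mathcal{F}$, then $(w,0)\in\mathcal{Z}_z$.
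\end{itemize}
If for some $K$ we have $\mathcal{V}_K(z)\neq T_zB$ for all $z\in B$, then the following holds.
\begin{itemize}
\item[(B)] On some open subset of $B$, there are a holomorphic function $\phi$ and constants $c_e$, not all zero, such that
$$d\phi(\mathcal{V}_K)=0,\qquad X_{u_e}\phi=c_e,\qquad X_T\phi=0,\qquad\sum_ec_e|v_e|^3=0 .$$
\end{itemize}
\end{lem}

\begin{proof}
We work near a point $z$ where (A) holds and $\mathcal{V}_K$ has maximal dimension. We first show that $\mathcal{V}_K(z)$ and the $X_{u_e}$ span $T_zB$. By symplectic duality, we must show that a vector $(w,v')$ killed by all $du_e$ and by all $df$, with $f$ admissible of degree $\geq K$, belongs to $\mathcal{Z}_z$.

The conditions $du_e=0$ read $v_e\cdot v'_e=0$, so $v'=\rho v$ by Lemma \ref{lemrigid}. Admissible functions are invariant by rotation, so after subtracting $(\rho q,\rho v)$ we may assume $v'=0$. The field $X_{u_e}$ is the derivative in $q$ along the vector $-\mu_e|v_e|^{-3}\xi_e\otimes v_e$, which depends on $v$ only. For $f\in\mathcal{F}$ and $j\geq K$, the function $X_{u_{e_1}}\cdots X_{u_{e_j}}f$ is admissible of degree $\geq K$. So $X_{u_{e_1}}\cdots X_{u_{e_j}}\partial_wf$ vanishes at $z$. By \eqref{eqdir}, the Taylor series at $q$ of $\partial_wf(\cdot,v)$ on $\mathcal{A}_v$ has no term of order $\geq K$. Thus (A) applies, and $(w,0)\in\mathcal{Z}_z$.

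The distribution $\mathcal{V}_K$ is involutive and is preserved by the $X_{u_e}$ and by $X_T$. So these fields descend to its local space of leaves, which has positive dimension. There they commute, and the $X_{u_e}$ span the tangent space. Choose a frame among the $X_{u_e}$, and coordinates in which it is the coordinate frame. All our fields commute with this frame, so they have constant coefficients. Let $\phi$ be the first coordinate. Then the $c_e=X_{u_e}\phi$ are constants, not all zero, and $X_T\phi$ is constant. By \eqref{eqXT}, the function $\sum c_e|v_e|^3=-MX_T\phi$ is constant. Applying $\Eu$ multiplies it by $-3$, so it is zero.
\end{proof}

By Proposition \ref{propred}, Theorem \ref{thmmain2} will follow once we find admissible functions satisfying (A) and show that (B) is impossible.

\section{The colinear $n$ body problem}

Here $d=1$, $\ell=0$ and $\mathcal{A}_v=E$. The free orbit meets the collision $e$ at the time $t_e=-q_e/v_e$.

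\subsection{The monodromy at order $3$}

Let $\gamma_a$ be a simple positive loop enclosing $t_a$ and no other collision time. Then $V_{\gamma_a}=2\pi\ii\,u_a$, so $u_a$ is admissible of degree $1$. By \eqref{eqpsi}, the residue of $\langle\psi,\psi\rangle\,dt$ at $t_a$ is
\begin{equation}\label{eqR}
R_a=2\sum_{e\neq a}\frac{\kappa_{ae}u_au_e}{q_ev_a-q_av_e}.
\end{equation}

\begin{lem}
The function $W_{ab}=\{u_a,R_b\}-\{u_b,R_a\}$ is admissible of degree $3$.
\end{lem}

\begin{proof}
As $\{u_a,u_b\}=0$, Lemma \ref{lemmagnus} shows that the commutator of $\Phi^\ep_{\gamma_a}$ and $\Phi^\ep_{\gamma_b}$ has leading term $\pm\ep^3X_f$, with $f=\{V_{\gamma_a},G_{\gamma_b}\}-\{V_{\gamma_b},G_{\gamma_a}\}$. The terms containing $S$ cancel by the Jacobi identity, and what remains is $-2\pi^2W_{ab}$. This function is homogeneous of degree $-2$ in $q$ and $-5$ in $v$, so $\Eu W_{ab}=3W_{ab}$.
\end{proof}

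Only pairs adjacent to $a$ contribute to \eqref{eqR}. For a triple $\tau$ of bodies, the expression $q_ev_a-q_av_e$ is the same up to sign for all distinct pairs $a,e\subset\tau$. We denote it by $\delta_\tau$. For fixed $v$, it is a linear form in $q$ involving exactly the three bodies of $\tau$, so the $\delta_\tau$ are pairwise non proportional. As $\{u_a,\delta_\tau\}$ depends on $v$ only,
\begin{equation}\label{eqW}
W_{ab}=\sum_\tau\frac{C^\tau_{ab}(v)}{\delta_\tau^2}.
\end{equation}

\begin{lem}\label{lemtriple}
Let $\tau$ be a triple. Assume that the velocities $y_i$ of its bodies with respect to its center of mass are not all zero and satisfy $\sum_{i\in\tau}m_iy_i^2=0$. Then $\{u_a,\delta_\tau\}\neq0$ for all $a\subset\tau$, and $C^\tau_{ab}(v)\neq0$ for some $a,b\subset\tau$.
\end{lem}

\begin{proof}
Call the bodies $1,2,3$. Reversing the orientation of a pair changes the signs of $q_e,v_e,\xi_e$, while we keep $|v_e|$ and $u_e$ unchanged. This does not affect \eqref{eqR}. So we may orient the three pairs cyclically:
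$$v_a=y_3-y_2,\qquad v_b=y_1-y_3,\qquad v_c=y_2-y_1.$$
These are non zero, since otherwise $y$ would be a complex multiple of a real vector. We have $\kappa_{ab}=-1/m_3$ and $\delta_\tau=q_av_b-q_bv_a$, and all formulas are invariant under cyclic permutation. Put $n_e=1/|v_e|$. The contribution of $\tau$ to $R_a$ is
$$2m_1m_2m_3\,\frac{n_a(n_b-n_c)}{\delta_\tau},$$
and
$$\{u_a,\delta_\tau\}=-\frac{u_a}{v_a}(\kappa_{aa}v_b-\kappa_{ab}v_a)=-\frac{n_a}{v_a}(m_3v_b-m_2v_c)=-(m_1+m_2+m_3)\frac{n_ay_1}{v_a}.$$
The vectors $(m_1y_1,m_2y_2,m_3y_3)$ and $(v_a,v_b,v_c)$ of $\C^3$ are both orthogonal to the two independent vectors $(1,1,1)$ and $(y_1,y_2,y_3)$. So they are proportional, and there is $\lambda\neq0$ such that
$$\{u_a,\delta_\tau\}=-\lambda n_a/m_1,\qquad\{u_b,\delta_\tau\}=-\lambda n_b/m_2,\qquad\{u_c,\delta_\tau\}=-\lambda n_c/m_3 .$$
This proves the first claim, and gives
$$C^\tau_{ab}=2\lambda m_3\,n_an_b\big(m_2(n_c-n_a)-m_1(n_b-n_c)\big).$$
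If $C^\tau_{ab},C^\tau_{bc},C^\tau_{ca}$ all vanish, then $m_1(n_b-n_c)=m_2(n_c-n_a)=m_3(n_a-n_b)$. The three differences add up to $0$ and the masses are positive, so $n_a=n_b=n_c$. Then $v_a^2=v_b^2=v_c^2\neq0$. This is impossible, because $\mu_av_a^2+\mu_bv_b^2+\mu_cv_c^2=(m_1+m_2+m_3)\sum m_iy_i^2=0$.
\end{proof}

\subsection{Non integrability}

\begin{proof}[Proof of Theorem \ref{thmmain2} for $d=1$]
We apply Lemma \ref{lemalt} with $\mathcal{F}=\{W_{ab}\}$. On a dense open subset of $B$, each triple $\tau$ has a non zero coefficient $C^\tau_{ab}$. For $n=3$, this is Lemma \ref{lemtriple}, which applies at every point of $B$. For $n\geq4$, the same lemma shows that some $C^\tau_{ab}$ with $a,b\subset\tau$ is a non zero homogeneous rational function of $(v_a,v_b)$. Its zeros lie on finitely many hyperplanes, and none of them contains the irreducible quadric $T=0$.

At such a point, assume that all $\partial_wW_{ab}$ are polynomials in $q$. By \eqref{eqW}, $\partial_wW_{ab}=-2\sum_\tau C^\tau_{ab}\,\delta_\tau(w)/\delta_\tau^3$, and the poles are distinct. So $\delta_\tau(w)=0$ for all $\tau$, which means that $w_a/v_a=w_b/v_b$ for all adjacent pairs. Hence $w\in\C v$, and (A) holds.

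Assume now that (B) holds and $n\geq4$. For the three pairs of a triple, the linear relation between $v_a,v_b,v_c$ gives $\sum\pm v_e^2X_{u_e}/\mu_e=0$. So the quadratic form $\sum\pm c_ev_e^2/\mu_e$, summed over these three pairs, vanishes on an open subset of $\{T=0\}$. It is then a multiple of $T$. But its rank is at most $2$ and $T$ has rank $n-1\geq3$, so it is zero. As $v_a^2,v_b^2,v_c^2$ are linearly independent, all $c_e$ vanish, a contradiction.

Finally assume that (B) holds and $n=3$. The cone $T=0$ is a union of two lines, so $v=sv^0$ on $B$ for a fixed $v^0$. The functions $s$ and $\delta=\delta_\tau$ are independent on $B$ and are killed by $X_T$. Choose $a,b$ with $C^\tau_{ab}\neq0$. The functions $f_j=X_{u_a}^jW_{ab}$ are admissible of degree $j+3$. By Lemma \ref{lemtriple} and homogeneity, they restrict to $B$ as
$$f_j=\lambda_j\,s^{-j-3}\delta^{-j-2},\qquad\lambda_j\in\C^*.$$
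So $df_K$ and $df_{K+1}$ are independent on $B$. Hence $X_T,X_{f_K},X_{f_{K+1}}$ are independent, and they span the tangent space of the $3$ dimensional manifold $B$. They all kill $\phi$, so $\phi$ is constant and all $c_e$ vanish, again a contradiction.
\end{proof}

This proves the second statement of Theorem \ref{thmmain1}. The first one follows, since the problem has $n-1\geq2$ degrees of freedom on $\M$.

\section{The $n$ body problem in dimension $d\geq2$}

\subsection{Loops around infinity}

The curve $\Gamma_z$ has one end above $t=\infty$ for each choice of signs $\sigma=(\sigma_e)$, on which $r_e\sim\sigma_e|v_e|t$. Let $\gamma_\sigma$ be a large positive circle in this end. We denote by $y_e$ the orthogonal projection of $q_e$ on $v_e^\perp$. It is constant along the free orbit, and $y_e^2=\Delta(q_e,v_e)/v_e^2\neq0$.

\begin{lem}
The $u_e$ are admissible of degree $1$. For adjacent pairs $a,b$, the function
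$$f_{ab}=\frac{y_a\cdot v_b}{|v_a|\,|v_b|^3\,y_a^2}+\frac{y_b\cdot v_a}{|v_b|\,|v_a|^3\,y_b^2}$$
is admissible of degree $2$.
\end{lem}

\begin{proof}
Write $q_e+tv_e=y_e+(t-t_e)v_e$. On the end $\sigma$, the last factor in \eqref{eqpsi} is
$$\frac{v_e}{v_e^2\,r_e}-\frac{(t-t_e)\,y_e}{y_e^2\,r_e}=\sigma_e\left(-\frac{y_e}{|v_e|\,y_e^2}+\frac{v_e}{|v_e|^3\,t}\right)+O(t^{-2}).$$
Defining $f_{ee'}$ by the same formula for all pairs $e,e'$, we obtain
$$\oint_{\gamma_\sigma}V\,dt=2\pi\ii\sum_e\sigma_eu_e,\qquad\oint_{\gamma_\sigma}\langle\psi,\psi\rangle\,dt=-2\pi\ii\sum_{e,e'}\sigma_e\sigma_{e'}\mu_e\mu_{e'}\kappa_{ee'}f_{ee'}.$$
These two integrals only depend on the homology class of the path. As $\Gamma_{z_0}$ is connected, each homology class contains a loop based at $z_0$.

For a loop $\gamma$ in the class of $\sum_\sigma\sigma_e\gamma_\sigma$, the function $V_\gamma$ is a non zero multiple of $u_e$. For a loop in the class of $\sum_\sigma\sigma_a\sigma_b\gamma_\sigma$ we have $V_\gamma=0$, and only the terms with $\{e,e'\}=\{a,b\}$ survive in the second integral. Since $\kappa_{ab}\neq0$, the function $G_\gamma$ is then a non zero multiple of $f_{ab}$. We conclude by Lemma \ref{lemmagnus}, noting that $f_{ab}$ is homogeneous of degree $-1$ in $q$ and $-3$ in $v$.
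\end{proof}

\subsection{Non integrability}

\begin{lem}\label{lemA}
The functions $f_{ab}$ satisfy (A) at every point of $B$.
\end{lem}

\begin{proof}
Let $w$ be as in (A). Fix a pair $b$ and an adjacent pair $a$, and let $k$ be the body of $b$ which is not in $a$. Along a line of $\mathcal{A}_v$ with direction $\eta_k$ and parameter $s$, the first term of $\partial_wf_{ab}$ is constant. The second one is $O(s^{-2})$ at infinity, because $\Delta(v_k,v_b)\neq0$. Their sum is a polynomial in $s$, so the second term is zero. It thus vanishes identically on $\mathcal{A}_v$.

Let $\omega$ and $\nu$ be the orthogonal projections of $w_b$ and $v_a$ on $v_b^\perp$, and let $P_b=P\cap v_b^\perp$. The space $P_b$ is non degenerate, $\nu\in P_b$, and $\nu^2\neq0$ by (G2). By \eqref{eqdir}, when $q$ moves in $\mathcal{A}_v$, the vector $q_b$ can be translated by any vector of $P$. The vanishing of the second term therefore reads
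$$(\omega\cdot\nu)\,y^2=2(y\cdot\nu)(y\cdot\omega)\qquad\text{for all }y\in y_b+P_b .$$
Putting $y=y_b+s\nu$ and comparing the coefficients of $s^2$, we get $\omega\cdot\nu=0$. As $y\cdot\nu$ is not identically zero, it follows that $y\cdot\omega=0$ on $y_b+P_b$.

Decompose $w=w'+w''$ along $P\oplus P^\perp$. We have just shown that for every pair $b$,
$$w'_b=\lambda_bv_b\quad\text{for some }\lambda_b\in\C,\qquad w''_b\cdot q''_b=0 .$$
In each triangle, two sides $v_a,v_b$ are independent, so the three numbers $\lambda_e$ are equal. Hence $w'=\lambda v$. By (G1) and Lemma \ref{lemrigid}, $w''=\rho q''$ with $\rho\in\mathfrak{so}(P^\perp)$. Extending $\rho$ by zero on $P$, we obtain $(w,0)=\lambda(v,0)+(\rho q,\rho v)\in\mathcal{Z}_z$.
\end{proof}

\begin{lem}\label{lemindep}
Let $P\subset\C^d$ be non degenerate of dimension $\geq2$. The functions $|v_e|^3$ are linearly independent on any open subset of the cone $\mathcal{C}_P=\{v\in E_1\otimes P,\ T(v)=0\}$ on which they are holomorphic.
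\end{lem}

\begin{proof}
A relation $\sum c_e|v_e|^3=0$ continues analytically along every path of the connected manifold formed by the points of $\mathcal{C}_P$ where no $v_e^2$ vanishes. Fix a pair $e$. Let $o_1,o_2\in P$ be orthonormal, and consider
$$v=\tfrac12\,\alpha\otimes(o_1+\ii o_2)+\tfrac12\,\beta\otimes(o_1-\ii o_2),\qquad\alpha,\beta\in E_1 .$$
Then $v_a^2=\alpha_a\beta_a$ for every pair $a$, and $T=\langle\alpha,\beta\rangle/2$. Take $\beta$ generic in the hyperplane $\beta_e=0$, so that $\beta_a\neq0$ for $a\neq e$. It is proportional to no $\xi_a$. For $n\geq4$ this is because the hyperplane has dimension $\geq2$, and for $n=3$ because $\xi_a$ has three distinct coordinates. So we can choose $\alpha$ with $\langle\alpha,\beta\rangle=0$ and all $\alpha_a\neq0$.

At this point of $\mathcal{C}_P$, only $v_e^2$ vanishes, and its differential is independent of $dT$. A small turn around $v_e^2=0$ in $\mathcal{C}_P$ thus changes the sign of $|v_e|$ and of no other $|v_a|$. Hence $c_e=0$.
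\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain2} for $d\geq2$]
By Proposition \ref{propred} and Lemmas \ref{lemalt} and \ref{lemA}, it remains to exclude (B). Let $(q,v,r)$ be a point of the open set given by (B), and let $P$ be the span of the $v_i$. For $v'\in\mathcal{C}_P$ close to $v$, the image of the linear map $L(\cdot,v')$ does not depend on $v'$. So there is $q'$ close to $q$ with $L(q',v')=\ell$. The relation $\sum c_e|v_e|^3=0$ therefore holds on an open subset of $\mathcal{C}_P$, which contradicts Lemma \ref{lemindep}.
\end{proof}

\section{First integrals on the whole phase space}\label{secall}

\subsection{The meromorphic Bruns theorem}

\begin{proof}[Proof of Theorem \ref{thmmain3}]
Let $F$ be a meromorphic first integral. After fixing generic values of the total momentum and of the position of the center of mass at time $0$, it becomes a time dependent meromorphic first integral on $\M$. Let $z$ be a generic point of $\M$, and put $h=H(z)$, $\ell=L(z)$.

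If $d\leq2(n-1)$, then $\rk\ell=2\lfloor d/2\rfloor$. So \eqref{eqrank} holds, $z\in\M_{h,\ell}$, and $F$ is constant on $\M_{h,\ell}$ by Theorem \ref{thmmain2}. If $d>2(n-1)$, then $\rk\ell=2(n-1)$ and the space $W=(\ker\ell)^\perp$ is non degenerate. At every point with angular momentum $\ell$, the positions and velocities span $W$. So the level through $z$ is a level of the $n$ body problem in $W$, to which Theorem \ref{thmmain2} applies. In both cases $F$ is constant on the generic common levels of the classical first integrals, so it is functionally dependent on them.

Assume that the problem is meromorphically integrable in the Liouville sense. At a generic point, the differentials of the commuting first integrals have a Lagrangian common kernel, which contains the tangent space of the level considered above. With $d'=\min(d,2n-2)$, this level has codimension $1+d'(d'-1)/2$ in a symplectic manifold of dimension $2(n-1)d'$. As $n\geq3$, we have $1+d'(d'-1)/2<(n-1)d'$. So the level is not isotropic, a contradiction.
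\end{proof}

\subsection{Levels with additional first integrals}

Let $\ell$ be real of rank $2s\leq2(n-1)$, and assume that \eqref{eqrank} fails, that is $d>n-1+s$. The subspace of $\C^d$ spanned by the positions and velocities is constant along each motion, and it contains $(\ker\ell)^\perp$. Its dimension is at most $n-1+s$, an inequality of Albouy and Chenciner \cite{AC}. Indeed, in a symplectic space of dimension $2(n-1)$, a subspace on which the form has rank $2s$ has dimension at most $n-1+s$.

If $s=n-1$, this subspace is the fixed space $(\ker\ell)^\perp$, and Theorem \ref{thmmain2} applies inside it. If $s<n-1$, there is a continuum of non degenerate subspaces $W\supset(\ker\ell)^\perp$ of dimension $n-1+s$. Condition \eqref{eqrank} holds in each of them, and the points of $\{H=h,L=\ell\}$ obtained there by rescaling good points span $W$. So the ratios of the Pl\"ucker coordinates of the span give non constant rational first integrals on $\{H=h,L=\ell\}$, and Theorem \ref{thmmain2} is false without \eqref{eqrank}. On the other hand, it shows that no further meromorphic first integral remains once $W$ is fixed.

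\begin{thebibliography}{99}

\bibitem{AC} A.~Albouy, A.~Chenciner, Le probl\`eme des $n$ corps et les distances mutuelles, Invent. Math. 131 (1998) 151--184.

\bibitem{BCS} A.~Bostan, T.~Combot, M.~Safey El Din, Computing necessary integrability conditions for planar parametrized homogeneous potentials, Proceedings of ISSAC 2014.

\bibitem{Boucher} D.~Boucher, Sur la non-int\'egrabilit\'e du probl\`eme plan des trois corps de masses \'egales, C. R. Acad. Sci. Paris 331 (2000) 391--394.

\bibitem{Bruns} H.~Bruns, \"Uber die Integrale des Vielk\"orper-Problems, Acta Math. 11 (1887) 25--96.

\bibitem{CombotAlg} T.~Combot, A note on algebraic potentials and Morales-Ramis theory, Celestial Mech. Dynam. Astronom. 115 (2013) 397--404.

\bibitem{Combot} T.~Combot, Integrability and non integrability of some $n$ body problems, arXiv:1509.08233 (2015).

\bibitem{Demailly} J.-P.~Demailly, Complex Analytic and Differential Geometry, Institut Fourier, Grenoble, 2012.

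\bibitem{Ghys} \'E.~Ghys, Sur les groupes engendr\'es par des diff\'eomorphismes proches de l'identit\'e, Bol. Soc. Brasil. Mat. 24 (1993) 137--178.

\bibitem{Tosel} E.~Julliard-Tosel, Bruns' theorem: the proof and some generalizations, Celestial Mech. Dynam. Astronom. 76 (2000) 241--281.

\bibitem{LR} F.~Loray, J.~C.~Rebelo, Minimal, rigid foliations by curves on $\mathbb{CP}^n$, J. Eur. Math. Soc. 5 (2003) 147--201.

\bibitem{MPC} A.~J.~Maciejewski, M.~Przybylska, T.~Combot, Non-integrability of the $n$-body problem, J. Eur. Math. Soc. (2025), doi:10.4171/JEMS/1717, arXiv:2502.01426.

\bibitem{Magnus} W.~Magnus, On the exponential solution of differential equations for a linear operator, Comm. Pure Appl. Math. 7 (1954) 649--673.

\bibitem{MRS} J.~J.~Morales-Ruiz, J.-P.~Ramis, C.~Sim\'o, Integrability of Hamiltonian systems and differential Galois groups of higher variational equations, Ann. Sci. \'Ecole Norm. Sup. 40 (2007) 845--884.

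\bibitem{MS} J.~J.~Morales-Ruiz, S.~Simon, On the meromorphic non-integrability of some $N$-body problems, Discrete Contin. Dyn. Syst. 24 (2009) 1225--1273.

\bibitem{Nakai} I.~Nakai, Separatrices for non solvable dynamics on $(\C,0)$, Ann. Inst. Fourier 44 (1994) 569--599.

\bibitem{Shibayama} M.~Shibayama, Non-integrability of the collinear three-body problem, Discrete Contin. Dyn. Syst. 30 (2011) 299--312.

\bibitem{Tsy1} A.~Tsygvintsev, The meromorphic non-integrability of the three-body problem, J. Reine Angew. Math. 537 (2001) 127--149.

\bibitem{Tsy2} A.~Tsygvintsev, On some exceptional cases in the integrability of the three-body problem, Celestial Mech. Dynam. Astronom. 99 (2007) 23--29.

\bibitem{Ziglin} S.~L.~Ziglin, Branching of solutions and non-existence of first integrals in Hamiltonian mechanics I, II, Funct. Anal. Appl. 16 (1982) 181--189 and 17 (1983) 6--17.

\end{thebibliography}

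\end{document}
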